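\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{open}[theorem]{Open Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\New}{Newt}
\DeclareMathOperator{\xc}{xc}
\DeclareMathOperator{\conv}{conv}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}

\title{An Exponential Gap Between Formulas and Monotone Formulas\\ from Newton Polytopes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We use Newton polytopes to show that negation gives exponential savings even to very simple formulas. We obtain two separations.
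\begin{enumerate}
\item There is a monotone Boolean function of $N$ variables that has De Morgan formulas of size $O(N^2)$, but whose monotone formulas have size $2^{\Omega(N/\log^2 N)}$. The function also has linear-size constant-depth circuits with a single parity gate. To our knowledge, all previous gaps between formula size and monotone formula size were quasi-polynomial.
\item There is a polynomial in $N$ variables, with non-negative coefficients and a depth-three formula of size $O(N^3)$, such that every monotone circuit computing any power of it has size $2^{\Omega(N)}$. This is optimal up to the constant in the exponent.
\end{enumerate}
The first separation comes from a new extended formulation lower bound, for a $0/1$ polytope over which linear functions can be optimized in linear time.
\end{abstract}

\section{Introduction} \label{sec:intro}

A monotone Boolean function $F$ has two formula sizes,
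\begin{align*}
L(F) &= \text{the least number of leaves in a formula for $F$ over $\{\wedge,\vee,\neg\}$},\\
L_+(F) &= \text{the least number of leaves in a formula for $F$ over $\{\wedge,\vee\}$},
\end{align*}
and the gap between them measures what negation is worth to a formula. For circuits, the corresponding gap was shown to be superpolynomial by Razborov~\cite{razborov} and exponential by Tardos~\cite{tardos}. For formulas, Raz and Wigderson~\cite{RW} proved an exponential lower bound on $L_+$ for perfect matching. Exponential monotone lower bounds are now known even for a function in logarithmic space~\cite{CGRSS}. However, none of these functions is known to have small formulas.

The known separations between $L$ and $L_+$ are much weaker. Extending work of Okol'nishnikova~\cite{okol} and of Ajtai and Gurevich~\cite{AG}, Cavalar and Oliveira~\cite{CO} found, for every $k$, a function of $N$ variables in $\mathsf{AC}^0$ with monotone depth $\Omega(\log^k N)$. Cavalar, G\"o\"os, Riazanov, Sofronova, and Sokolov~\cite{CGRSS} obtained quasi-polynomial bounds of this kind for monotone circuit size. These results scale a hard function down to polylogarithmically many variables, so they cannot give more than a quasi-polynomial gap. To the best of our knowledge, it has remained open whether $L_+$ can be exponential while $L$ is polynomial. Equivalently, can a monotone function in $\mathsf{NC}^1$ require monotone depth $N^{\Omega(1)}$? Here we show that it can. We give an explicit $F$ with
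\[
L(F) = O(N^2) \qquad\text{and}\qquad L_+(F) = 2^{\Omega(N/\log^2 N)}
\]
(Theorem~\ref{thm:formula}). The function lies in $\mathsf{AC}^0[\oplus]$, and one parity gate suffices.

We follow the route taken by Grochow~\cite{grochow}. He observed that a computation without cancellation carries with it an extended formulation of the Newton polytope of its output. A lower bound for the polytope is therefore a lower bound for the computation. From the polytope bounds of Fiorini \emph{et al.}~\cite{EF} and Rothvoss~\cite{rothvoss}, he deduced lower bounds on monotone projections and monotone formulas for several formal polynomials. A version of this connection for Boolean formulas is due to Hrube\v{s}~\cite{hrubes}, G\"o\"os, Jain, and Watson~\cite{GJW}, and Fiorini, Huynh, and Weltge~\cite{FHW}. To separate $L$ from $L_+$ in this way, one needs a polytope that is hard for linear programs but nearly trivial for other algorithms. Our main contribution is such a polytope (Theorem~\ref{thm:polytope}).

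Newton polytopes also give an optimal separation in the algebraic setting. Hrube\v{s} and Yehudayoff~\cite{HY}, motivated by monotone circuits with division, studied lower bounds that hold for \emph{all powers} of a polynomial. Cavalar, Fabris, Mukhopadhyay, Srinivasan, and Yehudayoff~\cite{CFMSY1} found a depth-three polynomial that requires monotone circuits of size $2^{\Omega(N)}$, but that result does not cover its powers. For powers, their recent paper~\cite{CFMSY2} proves a bound of $\exp(N^{\Omega(1)})$ for a family with uniform polynomial-size circuits, and a quasi-polynomial bound for a second family. Exponential bounds for powers also follow from the work of Hertrich and Stargalla~\cite{HS} on tropical circuits for directed spanning trees and bipartite matchings. Neither of those two polynomials is known to have small formulas. We prove a bound of $2^{\Omega(N)}$ for all powers of a depth-three polynomial, modeled on the one in~\cite{CFMSY1} (Theorem~\ref{thm:powers}).

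\begin{remark}[On Boolean circuits]
Our Boolean lower bound holds for monotone formulas, and hence for monotone circuit depth. We do not know the monotone circuit \emph{size} of $F$; see Section~\ref{sec:open}.
\end{remark}

The polytope encodes a parity contradiction on a graph, as in~\cite{GJW}. Our comparison of inputs with one, three, and seven violated constraints follows that paper, which in turn adapts~\cite{rothvoss}. The new ingredient is the encoding. The bit on an edge is represented by a choice between two short antipodal arcs of a cycle. Because the arcs are short, a formula with negations can tell whether two points lie on the same arc without knowing where the arcs are. This makes the function easy. Because the arcs contain more than one point, they can be slid around the cycle in steps that a small linear program barely detects. This makes the polytope hard. The sliding argument is inspired by the $\ell_\infty$ lower bound of Bar-Yossef, Jayram, Kumar, and Sivakumar~\cite{BJKS}, and the use of entropy to analyze factorizations comes from~\cite{BM,BP}.

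\section{Preliminaries} \label{sec:prelim}

Let $V$ be a set of $n$ \emph{blocks}, and let each $v\in V$ have a finite alphabet $\Sigma_v$. There is one variable $X_{v,\alpha}$ for each $v \in V$ and $\alpha\in\Sigma_v$, and $N$ denotes the number of variables. An \emph{assignment} is an element $a\in\prod_v\Sigma_v$. Its monomial is $X^a=\prod_v X_{v,a_v}$, and the exponent vector of this monomial is $\chi_a\in\{0,1\}^N$. A polynomial $f$ is \emph{set-multilinear} if it is a linear combination of the $X^a$. Its \emph{support} is the set of assignments with non-zero coefficient, and its \emph{Boolean function} is the monotone function
\[
B_f(X)=\bigvee_{a \text{ in the support of } f}\ \bigwedge_{v\in V} X_{v,a_v}\,.
\]

For any polynomial $h$, the \emph{Newton polytope} $\New(h)$ is the convex hull of the exponent vectors of $h$. We have $\New(h^k)=k\cdot\New(h)$.

A \emph{box} is a product $D=\prod_v D_v$ with $D_v\subseteq\Sigma_v$. We write $\chi_D\in\{0,1\}^N$ for the indicator vector of the pairs $(v,\alpha)$ with $\alpha\in D_v$. The box \emph{avoids} $f$ if it is disjoint from the support of $f$, that is, if $B_f(\chi_D)=0$. In that case every $\xi\in\New(f)$ satisfies the \emph{box inequality}
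\begin{equation} \label{eq:box}
\sum_{v\in V}\ \sum_{\alpha\notin D_v}\xi_{v,\alpha}\ \geq\ 1\,.
\end{equation}

\begin{definition}
An \emph{enclosure} of a set-multilinear polynomial $f$ is a polytope that contains $\New(f)$ and satisfies~\eqref{eq:box} for every box that avoids $f$.
\end{definition}

The \emph{extension complexity} $\xc(Q)$ of a polytope $Q$ is the least number of facets of a polytope that has $Q$ as an affine image. We use two standard facts. The first is
\begin{equation} \label{eq:balas}
\xc(Q_1\cap Q_2)\leq \xc(Q_1)+\xc(Q_2), \qquad
\xc(\conv(Q_1\cup Q_2))\leq \max\{\xc(Q_1),1\}+\max\{\xc(Q_2),1\},
\end{equation}
where the second inequality is a form of Balas's theorem (see~\cite[Section~4]{FHW}).

The second fact is the easy direction of Yannakakis's factorization theorem~\cite{yan}. Take points of $Q$ indexed by $x$ and valid inequalities for $Q$ indexed by $y$, and let $S(x,y)$ be the slack of point $x$ in inequality $y$. Then there are non-negative functions $u_r,v_r$ such that
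\begin{equation} \label{eq:fact}
S(x,y)=\sum_{r=1}^{R}u_r(x)\,v_r(y), \qquad R=\xc(Q)+1\,.
\end{equation}
(By Farkas's lemma, each slack is a non-negative combination of the constant $1$ and the facet slacks of the extension.)

A \emph{monotone arithmetic circuit} has sum and product gates of fan-in two, and its inputs are variables and non-negative real constants. Its size is the number of gates, counting inputs.

\section{Main lemmas} \label{sec:main}

Both lemmas turn a monotone computation into a statement about a Newton polytope. The first is the Boolean counterpart of Grochow's Main Lemma. It is a special case of the construction in~\cite{FHW}, and we include the short proof.

\begin{lemma} \label{lem:formula}
Let $f$ be a non-zero set-multilinear polynomial. If $B_f$ has a monotone formula with $s$ leaves, then $f$ has an enclosure $Q$ with $\xc(Q)\leq sN$.
\end{lemma}

\begin{proof}
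Let $\Delta$ be the convex hull of all the $\chi_a$. It is a product of simplices and has at most $N$ facets. We assign a polytope $Q_\varphi$ to each subformula $\varphi$. A leaf $X_{v,\alpha}$ gets the face of $\Delta$ on which $\xi_{v,\alpha}=1$. A disjunction gets the convex hull of the polytopes of its two children, and a conjunction gets their intersection. By~\eqref{eq:balas} and induction, $\xc(Q_\varphi)$ is at most $N$ times the number of leaves of $\varphi$. Also by induction, $\chi_a\in Q_\varphi$ whenever $\varphi(\chi_a)=1$.

It remains to show that $Q_\varphi$ satisfies~\eqref{eq:box} whenever $\varphi(\chi_D)=0$. At a leaf $X_{v,\alpha}$ we have $\alpha\notin D_v$ and $\xi_{v,\alpha}=1$, so the inequality holds. At a disjunction both children reject $\chi_D$, so the inequality holds on both polytopes and on their convex hull. At a conjunction some child rejects $\chi_D$, and the intersection lies in that child's polytope. Thus the polytope of the whole formula is an enclosure.
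\end{proof}

The second lemma adapts the usual decomposition of monotone circuits~\cite{JS} so that it is insensitive to scaling the Newton polytope. Hertrich and Stargalla~\cite{HS} earlier proved lower bounds with this kind of scale invariance.

\begin{lemma} \label{lem:power}
Let $f$ be a non-zero set-multilinear polynomial with $n\geq2$ blocks. Suppose that a monotone circuit of size $s$ computes a polynomial $h$ with $\New(h)=k\cdot\New(f)$ for some $k>0$. Then the support of $f$ can be partitioned into at most $s$ classes, each with a vector $t\in[0,1]^V$, such that the following hold.
\begin{enumerate}
\item The set $I=\{v : t_v>0\}$ satisfies $n/3<|I|\leq 2n/3$.
\item For all $a,a'$ in the class, $\New(f)$ contains the point whose block $v$ is $t_v\one_{a_v}+(1-t_v)\one_{a'_v}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix $a$ in the support of $f$. Then $k\chi_a$ is a vertex of $\New(h)$, and so it is an exponent vector of $h$. We walk down from the output gate and maintain non-negative vectors $\mu,\nu$ with three properties:
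\begin{itemize}
\item $\mu+\nu=k\chi_a$;
\item $\mu$ is an exponent vector of the current gate;
\item $\mu^*+\nu$ is an exponent vector of $h$ for every exponent vector $\mu^*$ of the current gate.
\end{itemize}
Initially $\mu=k\chi_a$ and $\nu=0$. At a sum gate, move to a child that has $\mu$ as an exponent vector. At a product gate, write $\mu=\mu_1+\mu_2$ with each $\mu_i$ an exponent vector of the corresponding child. Move to the child whose vector meets more blocks, and add the other vector to $\nu$. Since nothing cancels, the three properties persist.

Stop as soon as $\mu$ meets at most $2n/3$ blocks, which happens at the latest at an input. At that moment $\mu$ meets more than $n/3$ blocks. Classify the assignments by the gate at which their walks stop.

Suppose that the walks for $a$ and $a'$ stop at the same gate, with vectors $(\mu,\nu)$ and $(\mu',\nu')$. Then $\mu+\nu'\in k\cdot\New(f)$, so each of its blocks sums to $k$. The same is true of $\mu'+\nu'$. Hence $\mu$ and $\mu'$ have the same block sums, which we call $kt_v$. Block $v$ of $\mu$ is concentrated on $a_v$, and block $v$ of $\nu'$ is concentrated on $a'_v$. So $(\mu+\nu')/k$ is the required point.
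\end{proof}

\section{Applications}

\subsection{A simple polytope with no small enclosure} \label{sec:polytope}

Let $n=2^\ell$, and consider the de Bruijn graph with $V=\{0,1\}^\ell$ and $E=\{0,1\}^{\ell+1}$. An edge goes from its first $\ell$ bits to its last $\ell$ bits. Each edge has two \emph{ports}, one at each end. Every vertex has four ports, since a loop contributes two. The blocks are the vertices, and a letter of $\Sigma_v$ gives a value in $\Z_{10}$ to each port of $v$. Thus $N=10^4n$, and an assignment $a$ gives two values $a_e^-,a_e^+\in\Z_{10}$ to each edge $e$. Write $\|t\|$ for the distance from $t$ to $0$ on the cycle $\Z_{10}$, and define
\[
q(a)=\#\{e\in E:\ \|a_e^--a_e^+\|\geq3\}\bmod 2\,,\qquad f_n=\sum_{a:\ q(a)=0}X^a\,.
\]

\begin{theorem} \label{thm:polytope}
For $\ell\geq6$, every enclosure of $f_n$ has extension complexity at least $\exp\bigl(n/(600\ell)^2\bigr)-1$.
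\end{theorem}

We first choose the points and the inequalities. For $x\in\Z_{10}^E$, let $a^x$ be the assignment that puts $x_e$ on both ports of $e$. Clearly $q(a^x)=0$.

For $y\in\Z_{10}^E$, call a value $t$ on a port of $e$ \emph{near} if $\|t-y_e\|\leq1$, and \emph{far} if $\|t-y_e\|\geq4$. Fix a vertex $o$. Let $D^y_v$ consist of the letters in which every port is near or far, and in which the number of far ports is odd if $v=o$ and even otherwise. On one edge, two near values are at distance at most $2$, and so are two far values. A near value and a far value are at distance at least $3$. So for $a\in D^y$, the bit $q(a)$ is the parity of the total number of far ports, which is $1$. Hence $D^y$ avoids $f_n$.

The slack of $\chi_{a^x}$ in the box inequality of $D^y$ is
\[
S(x,y)=\#\{v:\ a^x_v\notin D^y_v\}-1\,.
\]
For $z\in\F_2^E$, let $\partial z\in\F_2^V$ record the parity, at each vertex, of the number of ports on edges with $z_e=1$. Put $T(z)=\partial z+\one_o$, and let $|T(z)|$ be its Hamming weight. Note that $5z$ is a well-defined element of $\Z_{10}^E$. If $y-x\in5z+\{-1,0,1\}^E$, then in $a^x$ the ports of $e$ are far when $z_e=1$ and near when $z_e=0$. Therefore
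\begin{equation} \label{eq:slack}
S(x,y)=|T(z)|-1\qquad\text{whenever } y-x\in5z+\{-1,0,1\}^E\,.
\end{equation}

Now fix an enclosure and a factorization~\eqref{eq:fact} of $S$. We smooth the factors. With $g$ uniform in $\{0,1\}^E\subseteq\Z_{10}^E$, define
\[
U_r(w)=\E\,u_r(w+g)\,,\qquad U_r^{e,b}(w)=\E\,[\,u_r(w+g)\mid g_e=b\,]\quad(b\in\{0,1\})\,,
\]
and define $V_r$ and $V_r^{e,b}$ from $v_r$ in the same way. Then
\begin{equation} \label{eq:mid}
U_r=\tfrac12\bigl(U_r^{e,0}+U_r^{e,1}\bigr)\,,\qquad U_r^{e,1}(w)=U_r^{e,0}(w+\one_e)\,,
\end{equation}
and likewise for $V_r$.

A \emph{position} is a pair $p=(w,w')$ of elements of $\Z_{10}^E$ with $w'-w=5z$ for some $z\in\F_2^E$. Its \emph{violation vector} is $T(z)$, and its \emph{slack} is $\sigma(p)=|T(z)|-1$. Averaging~\eqref{eq:slack} gives
\begin{equation} \label{eq:pos}
\sum_r U_r(w)V_r(w')=\sigma(p)\,.
\end{equation}
Define the \emph{influence} of an edge $e$ at $p$ by
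\[
\iota_e(p)=\sum_r\Bigl(\bigl|U_r^{e,1}(w)-U_r(w)\bigr|\,V_r(w')+U_r(w)\,\bigl|V_r^{e,1}(w')-V_r(w')\bigr|\Bigr)\,.
\]
By~\eqref{eq:mid}, replacing the superscript $1$ by $0$ does not change any summand.

We will need two lemmas. The first says that most edges have small influence.

\begin{lemma} \label{lem:influence}
Every position $p$ satisfies $\sum_{e}\iota_e(p)\leq 2\sigma(p)\sqrt{|E|\ln R}$.
\end{lemma}

\begin{proof}
Write $p=(w,w')$ and $\sigma=\sigma(p)$. By~\eqref{eq:mid}, the $r$-th summand of $\iota_e(p)$ is at most $2U_r(w)V_r(w')$. So by~\eqref{eq:pos} we may assume that $\sigma>0$.

Draw $g,g'$ independently and uniformly from $\{0,1\}^E$. Then draw an index $r$ with probability $u_r(w+g)v_r(w'+g')/\sigma$; these numbers sum to $1$ by~\eqref{eq:slack}. The index $r$ has marginal probability $U_r(w)V_r(w')/\sigma$. Conditioned on $r$, the bit $g_e$ has bias
\[
\beta_e(r)=\bigl|2\Pr[g_e=1\mid r]-1\bigr|=\frac{|U_r^{e,1}(w)-U_r(w)|}{U_r(w)}\,.
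\]
The bias $\beta'_e(r)$ of $g'_e$ is given by the same expression in $V_r$ and $w'$. Thus $\iota_e(p)=\sigma\,\E_r[\beta_e+\beta'_e]$.

By Pinsker's inequality, a bit of bias $\beta$ has entropy at most $\ln2-\beta^2/2$. Subadditivity of entropy now gives
\[
2|E|\ln2-\ln R\ \leq\ H(g,g'\mid r)\ \leq\ 2|E|\ln2-\tfrac12\sum_e\E_r\bigl[\beta_e^2+\beta_e'^2\bigr]\,.
\]
By Cauchy--Schwarz, $\sum_e\E_r[\beta_e+\beta'_e]\leq\sqrt{2|E|\cdot2\ln R}$.
\end{proof}

The second lemma says that sliding both coordinates of a position along edges of small influence preserves most of the factorization.

\begin{lemma} \label{lem:chain}
Let $p_j=(w_j,w'_j)$, for $j=0,\dotsc,m$, be positions with $p_j=p_{j-1}+(\one_{e_j},\one_{e_j})$. Then
\[
\sum_r\Bigl(\min_jU_r(w_j)\Bigr)\Bigl(\min_jV_r(w'_j)\Bigr)\ \geq\ \sigma(p_0)-\sum_{j=1}^m\bigl(\iota_{e_j}(p_{j-1})+2\iota_{e_j}(p_j)\bigr)\,.
\]
\end{lemma}

\begin{proof}
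Every finite sequence of pairs $(\alpha_i,\beta_i)$ of non-negative numbers satisfies
\begin{equation} \label{eq:min}
\min_i\alpha_i\cdot\min_i\beta_i\ \geq\ \alpha_0\beta_0-\sum_i\bigl(|\alpha_{i+1}-\alpha_i|\,\beta_i+\alpha_i\,|\beta_{i+1}-\beta_i|\bigr)\,.
\end{equation}
Indeed, at index $i$ the two running minima are at most $\alpha_i$ and $\beta_i$. In the next step they drop by at most $|\alpha_{i+1}-\alpha_i|$ and $|\beta_{i+1}-\beta_i|$.

Fix $r$. Apply~\eqref{eq:min} to the sequence of pairs $(U_r(w_j),V_r(w'_j))$, with the pair
\[
\bigl(U_r^{e_j,1}(w_{j-1}),\,V_r^{e_j,1}(w'_{j-1})\bigr)=\bigl(U_r^{e_j,0}(w_j),\,V_r^{e_j,0}(w'_j)\bigr)
\]
inserted between terms $j-1$ and $j$. The step into the inserted pair costs exactly the $r$-th summand of $\iota_{e_j}(p_{j-1})$. The step out of it costs at most twice the $r$-th summand of $\iota_{e_j}(p_j)$, because $U_r^{e,0}\leq2U_r$ and $V_r^{e,0}\leq2V_r$. Omitting the inserted pairs can only increase the minima. Now sum over $r$ and use~\eqref{eq:pos}.
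\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:polytope}]
Choose vertices $c_1,\dotsc,c_7$ independently and uniformly. For $i<j$, the $\ell$ substrings of length $\ell+1$ of the concatenation $c_ic_j$ form a walk $P_{ij}$ from $c_i$ to $c_j$. Each edge of this walk is uniformly distributed in $E$. Let $z_{ij}\in\F_2^E$ count the edges of the walk modulo $2$, so that $\partial z_{ij}=\one_{c_i}+\one_{c_j}$.

Next choose $z$ uniformly subject to $T(z)=\sum_{i=1}^7\one_{c_i}$. Such a $z$ exists because the graph is connected. Finally, choose $w\in\Z_{10}^E$ uniformly and independently, and put $w'=w+5z$. The position $(w,w')$ has slack at most $6$.

Identify $\{1,\dotsc,7\}$ with the points of the Fano plane. Let $A$ be one of its seven lines, let $i_1<i_2<i_3<i_4$ be the points off $A$, and put $z_A=z_{i_1i_2}+z_{i_3i_4}$. The position
\[
p^A=(w+5z_A,\ w')
\]
has violation vector $\sum_{i\in A}\one_{c_i}$. Its slack is $2$ if these three vertices are distinct, and $0$ otherwise. Hence $\E\,\sigma(p^A)\geq2-6/n$.

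We now form a chain of positions as in Lemma~\ref{lem:chain}, starting at $p^A$. Traversing the edges of $P_{ij}$ five times adds $5z_{ij}$ to both coordinates, and traversing them ten times changes nothing. For each of the six pairs $i<j$ off $A$, traverse $P_{ij}$ ten times. Then traverse $P_{i_1i_2}$ five times and $P_{i_3i_4}$ five times. This chain has $70\ell$ steps, and it has the following two properties.
\begin{enumerate}
\item[(a)] Its first coordinates include $w+5z_A$ and $w$.
\item[(b)] Its second coordinates include $w'$, and $w'+5z_{ij}$ for every pair $i<j$ off $A$.
\end{enumerate}
Let $M_r^A$ be the minimum of $U_r$ over the first coordinates of the chain, times the minimum of $V_r$ over the second coordinates.

We claim that the $M_r^A$ retain almost all of the slack of $p^A$. Conditioned on $c_1,\dotsc,c_7$, each position of the chain is uniform among the positions with violation vector $\sum_{i\in A}\one_{c_i}$. This distribution does not depend on the $c_i$ with $i\notin A$, and those vertices determine the edges of the chain. Thus any one position $p$ of the chain is independent of any one edge $e$ of the chain, and $e$ is uniform in $E$. Since $\sigma(p)\leq2$ and $|E|=2n$, Lemma~\ref{lem:influence} gives $\E\,\iota_e(p)\leq4\sqrt{\ln R/(2n)}$. By Lemma~\ref{lem:chain},
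\begin{equation} \label{eq:lower}
\E\sum_rM_r^A\ \geq\ 2-\frac6n-840\,\ell\sqrt{\frac{\ln R}{2n}}\,.
\end{equation}

On the other hand, no index $r$ serves two lines. Suppose that $M_r^A>0$ and $M_r^B>0$ for distinct lines $A$ and $B$. Write $A\cap B=\{k\}$ and $A\setminus B=\{i,j\}$ with $i<j$. By (a) for $A$ we have $U_r(w+5z_A)>0$, and by (b) for $B$ we have $V_r(w'+5z_{ij})>0$. But the position $(w+5z_A,\,w'+5z_{ij})$ has violation vector $\one_{c_k}$, so its slack is $0$. This contradicts~\eqref{eq:pos}.

By (a) and (b) we also have $M_r^A\leq U_r(w)V_r(w')$ for every $A$. Therefore
\[
\sum_A\sum_rM_r^A\ \leq\ \sum_rU_r(w)V_r(w')\ \leq\ 6\,.
\]
So the right side of~\eqref{eq:lower} is at most $6/7$. For $n\geq64$ this forces $840\,\ell\sqrt{\ln R/(2n)}\geq1$, and hence $\ln R\geq n/(600\ell)^2$.
\end{proof}

\subsection{Monotone formula and depth lower bounds}

\begin{theorem}[Lemma~\ref{lem:formula} + Theorem~\ref{thm:polytope}] \label{thm:formula}
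The monotone function $F=B_{f_n}$, of $N=10^4n$ variables, has the following properties.
\begin{enumerate}
\item Every monotone formula for $F$ has size $2^{\Omega(N/\log^2N)}$. Consequently, every monotone circuit of fan-in two for $F$ has depth $\Omega(N/\log^2N)$.
\item $F$ has a constant-depth circuit with $O(N)$ wires, consisting of unbounded fan-in AND and OR gates, negations, and a single parity gate. It also has a De Morgan formula of size $O(N^2)$ and depth $O(\log N)$.
\end{enumerate}
\end{theorem}

The upper bound comes from the fact that $q$ has degree two in the blocks, so that its constancy on a box can be tested locally.

\begin{lemma} \label{lem:local}
Let $D$ be a box and let $b\in D$. If $q$ is not constant on $D$, then some $a\in D$ with $q(a)\neq q(b)$ agrees with $b$ outside the endpoints of a single edge.
\end{lemma}

\begin{proof}
The function $q$ is a sum, over $\F_2$, of one term per edge, and each term depends only on the letters at the endpoints of its edge. So we can write
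\[
q(a)-q(b)=\sum_v\phi_v(a_v)+\sum_{\{u,v\}}\phi_{uv}(a_u,a_v)\,,
\]
where the second sum is over pairs of distinct adjacent vertices, $\phi_v(b_v)=0$, and $\phi_{uv}$ vanishes whenever $a_u=b_u$ or $a_v=b_v$. Suppose that no $a$ as in the statement exists. Changing one letter of $b$ shows that each $\phi_v$ vanishes on $D_v$. Changing two adjacent letters then shows that each $\phi_{uv}$ vanishes on $D_u\times D_v$. Hence $q$ is constant on $D$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:formula}]
By Lemma~\ref{lem:formula} and Theorem~\ref{thm:polytope}, a monotone formula for $F$ has at least $\bigl(\exp(n/(600\ell)^2)-1\bigr)/N$ leaves. A circuit of depth $d$ and fan-in two unfolds into a formula with at most $2^d$ leaves. This proves the first part.

For the second part, view the input as $\chi_D$. Let $b_v$ be the first letter of $D_v$ in some fixed order, or a default letter if $D_v$ is empty. Let $\tau_e$ be the statement that $q(b)$ can be changed by replacing the letters at the endpoints of $e$ with letters from the corresponding sets $D_v$. By Lemma~\ref{lem:local},
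\[
F(\chi_D)=\bigwedge_{v}[D_v\neq\emptyset]\ \wedge\ \Bigl(\bigvee_e\tau_e\ \vee\ \neg\bigoplus_e\bigl[\|b_e^--b_e^+\|\geq3\bigr]\Bigr)\,.
\]
Each bracket depends on $O(1)$ input bits. So does each $\tau_e$, since changing the letters at the endpoints of $e$ affects only the terms of $q$ for edges incident to those endpoints. This is the required circuit. The parity of $2n$ bits has a De Morgan formula of size $O(n^2)$ and depth $O(\log n)$, which gives the formula.
\end{proof}

The same lemma shows how simple the polytope is algorithmically.

\begin{corollary}
The $0/1$ polytope $\New(f_n)\subseteq\R^N$ has extension complexity $2^{\Omega(N/\log^2N)}$, but any linear function can be minimized over it with $O(N)$ arithmetic operations and comparisons.
\end{corollary}

\begin{proof}
The polytope is itself an enclosure, so Theorem~\ref{thm:polytope} applies. To minimize a linear function, let $b$ take the cheapest letter in each block. If $q(b)=0$, then $b$ is optimal. Otherwise, let $a$ be an optimal assignment and apply Lemma~\ref{lem:local} to the box $\prod_v\{a_v,b_v\}$. The resulting assignment lies in the support, costs no more than $a$, and differs from $b$ only at the endpoints of one edge. There are $O(n)$ such modifications of $b$, and each can be evaluated in constant time.
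\end{proof}

\subsection{Lower bounds for powers of a depth-three polynomial} \label{sec:powers}

Fix a family of $d$-regular expander graphs, with $d$ constant~\cite{HLW}. All we need is a constant $\gamma>0$ such that, in the graph $(V,E)$ on $n$ vertices, every $I\subseteq V$ with $n/3\leq|I|\leq2n/3$ is joined to its complement by at least $\gamma n$ edges. Again the blocks are the vertices. A letter of $\Sigma_v$ now gives one \emph{bit} to each of the $d$ ports of $v$, so $N=2^dn$. Call an edge \emph{full} in an assignment $a$ if both of its ports carry a $1$, and define
\[
g_n=\sum_a\Bigl(1-\sum_{e\in E}a_e^-a_e^+\Bigr)^2X^a\,.
\]
The coefficients are non-negative. The support consists of all assignments except those with exactly one full edge.

\begin{theorem}[Lemma~\ref{lem:power} + Kaibel and Weltge's bound] \label{thm:powers}
The polynomial $g_n$ has a depth-three formula of size $O(N^3)$. For every $k\geq1$, every monotone circuit computing $g_n^k$ has size at least $(3/2)^{\gamma n}=2^{\Omega(N)}$. The same bound holds for every polynomial whose Newton polytope is a positive multiple of $\New(g_n)$.
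\end{theorem}

The bound is tight up to the constant in the exponent, since $g_n$ has only $2^{O(N)}$ monomials. We will use the combinatorial core of Kaibel and Weltge's proof of the lower bound of Fiorini \emph{et al.}

\begin{lemma}[Kaibel and Weltge~\cite{KW}] \label{lem:KW}
Let $\mathcal{P}$ be a set of pairs $(S,T)$ of disjoint subsets of an $m$-element set. If $|S\cap T'|\neq1$ for all $(S,T),(S',T')\in\mathcal{P}$, then $|\mathcal{P}|\leq2^m$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:powers}]
Expanding the square writes the coefficient of $X^a$ as a linear combination of $O(n^2)$ functions of the form $\prod_v\psi_v(a_v)$. Each such function contributes the product of linear forms $\prod_v\sum_\alpha\psi_v(\alpha)X_{v,\alpha}$. This gives the depth-three formula.

Now take a monotone circuit of size $s$ as in the theorem, and apply Lemma~\ref{lem:power}. Call an assignment \emph{clean} if it has no full edge. There are $3^{|E|}$ clean assignments, and all of them are in the support of $g_n$. Fix a class, with its vector $t$ and its set $I$. Call an edge \emph{crossing} if it has exactly one endpoint in $I$, and let $m\geq\gamma n$ be the number of crossing edges. Split the clean assignments of the class into at most $3^{|E|-m}$ groups, according to their values on the non-crossing edges.

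Consider one group. For $a$ in the group, let $S_a$ be the set of crossing edges whose port inside $I$ carries a $1$. Let $T_a$ be the set of crossing edges whose port outside $I$ carries a $1$. These two sets are disjoint, and they determine $a$ within the group.

Suppose that $S_a\cap T_{a'}=\{e\}$ for some $a,a'$ in the group, and let $j$ be the endpoint of $e$ in $I$. Define a box by
\[
D_j=\{a_j\}\,,\qquad D_v=\{a_v,a'_v\}\ \text{ for } v\in I\setminus\{j\}\,,\qquad D_v=\{a'_v\}\ \text{ for } v\notin I\,.
\]
Take any assignment in $D$. It agrees with both $a$ and $a'$ on the non-crossing edges, so none of these is full. A crossing edge takes its outer port from $a'$. It is therefore full exactly when it takes its inner port from $a$ and belongs to $S_a\cap T_{a'}$. Hence $e$ is the one and only full edge, and $D$ avoids $g_n$. But at the point of $\New(g_n)$ provided by Lemma~\ref{lem:power}, the left side of~\eqref{eq:box} is at most $1-t_j<1$. This is a contradiction.

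By Lemma~\ref{lem:KW}, each group thus has at most $2^m$ members. So each class contains at most a $(2/3)^{\gamma n}$ fraction of the clean assignments, and $s\geq(3/2)^{\gamma n}$.
\end{proof}

\section{Open questions} \label{sec:open}

Lemma~\ref{lem:formula} is a statement about formulas. A subcircuit that is used twice may have to contribute two different points of its polytope, so the construction does not handle shared gates.

\begin{open}
Does the function $F$ of Theorem~\ref{thm:formula} require monotone \emph{circuits} of size $2^{N^{\Omega(1)}}$?
\end{open}

Our function needs its parity gate to evaluate $q$ at a single point of a box. Shrinking the graph until this parity is computable in $\mathsf{AC}^0$ leaves only a quasi-polynomial bound.

\begin{open}
Is there a monotone function in $\mathsf{AC}^0$ with monotone formula size $2^{N^{\Omega(1)}}$?
\end{open}

The factor $\log^2N$ in Theorem~\ref{thm:formula} is the squared length of the walks along which we slide. Strongly exponential monotone formula lower bounds are known for other explicit functions~\cite{PR}, so this loss may be avoidable.

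\begin{open}
Is there a monotone function with $L(F)=N^{O(1)}$ and $L_+(F)=2^{\Omega(N)}$?
\end{open}

Finally, Theorem~\ref{thm:powers} covers powers of $g_n$ but not arbitrary multiples of it. The problem of Hrube\v{s} and Yehudayoff~\cite{HY}, to prove lower bounds for monotone circuits with division, is not resolved by our results.

\end{document}
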